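\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}
\newenvironment{proof}{\noindent{\bf Proof:}}{\hfill$\Box$\medskip}

\title{On the working space and the size of $LR(k)$-parsers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A parser needs memory for its tables and memory for its work on the input.
For the second kind, the bound of $O(\log^2 n)$ bits on inputs of length $n$
goes back to 1965. We show that every $LR(k)$-grammar can be parsed
deterministically in space $O(\log^2 n/\log\log n)$. The bound holds for the
whole class LogDCFL, which is therefore properly contained in
$\mathrm{DSPACE}(\log^2 n)$. For the first kind, we determine the worst-case
size of a deterministic pushdown parser for an $LR(k)$-grammar $G$ with
terminal alphabet $\Sigma$. If $|G|$ exceeds a constant multiple of
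$k^2|\Sigma|$, this size is $2^{\Theta(|G||\Sigma|^k)}$. Thus Knuth's
construction is optimal up to the constant in the exponent. In contrast,
$L(G)$ is always accepted by a deterministic pushdown automaton of size
$2^{O((k+1)|G|)}$.
\end{abstract}

\section{Introduction}

The $LR(k)$-grammars of Knuth \cite{Kn} generate exactly the deterministic
context-free languages, and they can be parsed in linear time. The cost of the
method lies in its memory. For a grammar $G$ with terminal alphabet $\Sigma$,
the canonical parser has tables of size $2^{O(|G||\Sigma|^k)}$ \cite{SiSo}, and
its stack grows linearly with the length $n$ of the input. Blum \cite{Bl}
obtains much smaller tables by letting the parser maintain a graph of size
$O(|G|n)$ in place of the stack. This exchange of one kind of memory for the
other leads to two questions.

The first question is: How little working space suffices for $LR(k)$-parsing,
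if the parser may use any data structure and may reread its input? Lewis,
Stearns and Hartmanis \cite{LSH} showed in 1965 that $O(\log^2 n)$ bits suffice
for every context-free language. For deterministic languages, Cook \cite{Co}
achieved the same space together with polynomial time; see also \cite{BCMV}.
To our knowledge, no smaller deterministic space bound has been proved for
these languages. The question is also one of complexity theory. The class
LogDCFL of problems which are logspace reducible to deterministic context-free
languages is characterized by auxiliary pushdown automata \cite{Su} and by
owner-write parallel machines \cite{DyRu}. Space $o(\log^2 n)$ is known for some
parts of this class. Allender and Lange \cite{AlLa} obtained
$O(\log^2 n/\log\log n)$ for reach-unambiguous logarithmic space. Cook and Mertz
\cite{CoMe} obtained $O(\log n\log\log n)$ for the tree evaluation problem,
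which had been proposed in \cite{CMWBS} as a problem in LogDCFL that might need
$\Omega(\log^2 n)$ space.

Our main result is that every $LR(k)$-grammar can be parsed, and every problem
in LogDCFL can be decided, in deterministic space
$$O(\log^2 n/\log\log n).$$
The algorithm of Cook and Mertz needs a tree of small height which is known in
advance. A pushdown computation can be described by a recursion of logarithmic
depth, but the argument of each call depends on the results of the earlier
calls. If these dependencies are written out, the height becomes polynomial in
$n$. We therefore write out only $\Theta(\log\log n)$ levels at a time. Such a
group of levels can be evaluated with $O(\log n)$ bits, which is what the usual
method spends on a single level. The resulting parser is not a practical one,
since its running time is superpolynomial.

The second question is: How large must the tables be, if the parser reads its
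input once and has nothing but a stack? Ukkonen \cite{Uk1} proved a lower bound
of $2^{\Omega(\sqrt{|G|})}$, which is the motivation of \cite{Bl}. He also
showed that the general upper bound is far too large for grammars without
right recursion \cite{Uk2}. We prove that in the worst case it is correct:
there are $LR(k)$-grammars for which every deterministic pushdown parser has
size $2^{\Omega(|G||\Sigma|^k)}$. The doubly exponential dependence on $k$ is
caused by the obligation to output the derivation. For recognition alone, we
construct a deterministic pushdown automaton of size $2^{O((k+1)|G|)}$.

\section{Basic Notions}

We use the standard theory of $LR(k)$-parsing \cite{AhUl,SiSo}. Let
$G=(V,\Sigma,P,S)$ be a reduced context-free grammar with total vocabulary $V$
and $|\Sigma|\ge 2$. We assume that $S$ occurs in no right side. The {\em size}
$|G|$ is the sum of the lengths $|A\alpha|$ over all productions
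$A\to\alpha$. For a terminal word $w$, $FIRST_k(w)$ is its prefix of length
$\min\{k,|w|\}$. All derivations are rightmost. The grammar is $LR(k)$ if, for
terminal words $w,x,y$, the conditions
$$S\stackrel{*}{\Rightarrow}\alpha Aw\Rightarrow\alpha\beta w,\qquad
S\stackrel{*}{\Rightarrow}\gamma Bx\Rightarrow\alpha\beta y,\qquad
FIRST_k(w)=FIRST_k(y)$$
imply $\alpha=\gamma$, $A=B$ and $x=y$. Such a grammar is unambiguous. The
{\em right parse} of a sentence is the sequence of productions of its
derivation in reverse order.

A move of a deterministic pushdown transducer depends on the state, on the top
stack symbol and, unless it is an $\varepsilon$-move, on the input symbol which
it consumes. It changes the state, replaces the top symbol by a word and writes
a word. No move is possible in a final state or with an empty stack. The
{\em size} of the transducer is the number of states and stack symbols plus the
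total length of its transitions. A {\em pushdown parser} for $G$ is such a
transducer which accepts exactly the words $w\$$ with $w\in L(G)$ and writes
the right parse of $w$. Here $\$$ is an endmarker. The canonical
$LR(k)$-parser is a pushdown parser of size $2^{O(|G||\Sigma|^k)}$. For fixed
$G$ and $k$, it makes $O(n)$ moves.

Working space is measured on a deterministic Turing machine with a two-way
read-only input tape and a write-only output tape. A {\em deterministic
auxiliary pushdown automaton} is such a machine with an additional stack, which
is not counted as space. Sudborough \cite{Su} proved that LogDCFL is the class
of languages accepted by these automata in logarithmic space and polynomial
time. Logarithms have base two.

Section 3 describes a pushdown computation by a recursion with a constant
number of calls per level. Section 4 proves the form of the Cook--Mertz
procedure which we need, and Section 5 combines the two. Section 6 treats the
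second question and can be read independently.

\section{The Doubling of Pushdown Computations}

The recursion of this section is a variant of the one used by Dymond and Ruzzo
\cite{DyRu} for parallel recognition. The idea of representing a part of the
stack by the computation which produced it already underlies \cite{Co,BCMV}.

Let $M$ be a deterministic auxiliary pushdown automaton with space
$s=s(n)\ge\log n$ and time $t=t(n)\le 2^{O(s)}$, where $s$ and $t$ are
computable in space $O(s)$. Fix an input of length $n$. From now on, a
{\em state} of $M$ consists of its finite control, its work tapes and all head
positions. It has $O(s)$ bits. At the cost of a constant factor in $t$, we may
assume that each state is of one of three kinds.
\begin{enumerate}
\item A {\em push state} determines a symbol to be pushed and the next state.
\item A {\em pop state} removes the top symbol. The state and this symbol
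determine the next state.
\item An {\em internal state} determines the next state and ignores the stack.
\end{enumerate}
Halting states are internal and are their own successors. A configuration is a
pair $(p,\gamma)$ of a state and a stack, with the top at the right. Its
{\em height} is $|\gamma|$. It is {\em blocked} if $p$ is a pop state and
$\gamma=\varepsilon$. The automaton starts in $(p_0,\varepsilon)$. By using a
bottom marker, it never becomes blocked from there.

A {\em segment} is a triple $\pi=(q,\tau,j)$ such that $M$ can make $\tau$
steps from $(q,\varepsilon)$ and then has height at least $j$. It denotes the
word $[\pi]$ formed by the lowest $j$ stack symbols at that moment. It has
{\em rank} $i$ if $\tau\le 2^i$. A prefix of $[\pi]$ is obtained by decreasing
$j$.

A {\em query of rank} $i$ is a triple $(p,\pi,\theta)$, where $p$ is a state,
$\pi$ is a segment of rank $i$ and $0\le\theta\le 2^i$. Its {\em run} is the
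computation from $(p,[\pi])$, stopped after $\theta$ steps or in a blocked
configuration, whichever comes first. Its {\em answer} consists of
\begin{itemize}
\item the time, state and height $(\theta',p',j')$ of the last configuration of
the run, and
\item the time, state and height $(\theta^*,p^*,j^*)$ of the first
configuration of minimal height.
\end{itemize}
The answer describes the final stack completely. Let $\pi=(q,\tau,j)$. The run
neither inspects nor changes the lowest $j^*$ symbols. From time $\theta^*$ on,
it behaves above these symbols like the computation from $(p^*,\varepsilon)$.
Hence the final stack is
\begin{equation}\label{split}
[(q,\tau,j^*)]\;[(p^*,\theta'-\theta^*,j'-j^*)],
\end{equation}
and both triples are segments of rank $i$. If $\theta'<\theta$ then the run
ends blocked, and the final stack is empty.

The following algorithm uses queries of rank $i$ to simulate up to $2^{i+1}$
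steps on a stack given by several segments.

\medskip
\noindent{\bf Algorithm} {\sc Advance}\\
{\bf Input:} A state $p$, a list $\pi_1,\ldots,\pi_L$ of $L\ge1$ segments of
rank $i$, and $\theta\le 2^{i+1}$.\\
{\bf Output:} A state and a list which describe the configuration reached from
$(p,[\pi_1]\cdots[\pi_L])$ after $\theta$ steps or upon blocking.\\
{\bf Method:} While $\theta>0$ and the list is not empty:
\begin{itemize}
\item[(1)] Let $\pi$ be the last segment and $\eta:=\min\{\theta,2^i\}$. Ask
the query $(p,\pi,\eta)$.
\item[(2)] If $\theta'=\eta$, replace $\pi$ by the two segments in
(\ref{split}). Otherwise, delete $\pi$.
\item[(3)] Set $p:=p'$ and $\theta:=\theta-\theta'$.
\end{itemize}

\begin{lem}\label{double}
A query of rank $i+1$ can be answered in space $O(s+i)$ by asking at most
twelve queries of rank $i$, one after the other.
\end{lem}
\begin{proof}
By (\ref{split}), after each iteration of {\sc Advance} the state and the list
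describe the current configuration. The list becomes empty only if this
configuration is blocked while $\theta>0$. After one replacement we have
$\theta\le 2^i$, and after two we have $\theta=0$. So there are at most two
replacements and at most $L+2$ deletions. Thus at most $L+4$ queries are asked,
and the list never has more than $L+2$ members.

The algorithm can also keep track of the first configuration of minimal height.
For each answer, it adds the time already simulated to $\theta^*$ and the total
length of the lower segments to $j^*$. It then compares the result with the
best configuration found so far, beginning with the initial one.

Now let $(p,(q,\tau,j),\theta)$ be a query of rank $i+1$. First apply
{\sc Advance} to the state $q$, the single segment $(q,0,0)$ and the number
$\tau$. This takes at most five queries. Since $M$ can make these $\tau$ steps,
the result is a nonempty list of at most three segments of rank $i$. Shorten
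them from the top until their total length is $j$, keeping segments of length
zero in the list. The list now denotes $[(q,\tau,j)]$. Apply {\sc Advance} to
$p$, this list and $\theta$. This takes at most seven queries and yields the
answer.
\end{proof}

The next section will evaluate our procedures on arbitrary bit strings. We
therefore turn them into total functions. Let $h:=\lceil\log t\rceil=O(s)$.
Choose $\ell=\Theta(s)$, $\ell\ge 2^{10}$, such that all queries of rank at
most $h$ and their answers can be encoded by $\ell$ bits.

For $i<h$ and $1\le r\le 13$, define $g_{i,r}(u,v_1,\ldots,v_{r-1})$ as
follows. Run the procedure of Lemma~\ref{double} on $u$, and supply
$v_1,v_2,\ldots$ as the answers to its queries without checking that they are
true. For $r\le12$, the value is the $r$th query. For $r=13$, it is the final
answer. If this object is not produced, or if a string has the wrong format or
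a number leaves its range, the value is $0^\ell$. No test is made whether a
triple really is a segment. These functions are computable in space $O(\ell)$,
uniformly in $i$ and $r$.

Let $F_0$ answer queries of rank zero by direct simulation and return $0^\ell$
on all other strings. This also takes space $O(\ell)$. Define
$F_{i+1}:\{0,1\}^\ell\to\{0,1\}^\ell$ by
\begin{equation}\label{rec}
\begin{array}{rcll}
u_r&:=&g_{i,r}(u,v_1,\ldots,v_{r-1}),\qquad v_r\;:=\;F_i(u_r)
 &\quad(1\le r\le12),\\[2pt]
F_{i+1}(u)&:=&g_{i,13}(u,v_1,\ldots,v_{12}).
\end{array}
\end{equation}
By Lemma~\ref{double} and induction, $F_i(u)$ is the answer to $u$ whenever $u$
is a query of rank $i$. The direct evaluation of (\ref{rec}) stores
$\Theta(\ell)$ bits on each of the $h$ levels. For a pushdown parser, this gives
the classical bound $O(\log^2 n)$.

\section{The Evaluation Procedure of Cook and Mertz}

A {\em program of length} $b$ has an input $y_0\in\{0,1\}^\ell$ and $b$
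instructions. The $r$th instruction defines $y_r\in\{0,1\}^\ell$ by applying a
total function $\varphi_r$ to at most thirteen of the values
$y_0,\ldots,y_{r-1}$. The indices of these operands are fixed. The result is
$y_b$.

The following lemma is the algorithm of Cook and Mertz \cite{CoMe}, with the
packing of several bits into one field element described by Goldreich
\cite{Go}. Williams \cite{Wi} used it with whole blocks of a Turing machine
computation as the functions $\varphi_r$. We include the proof because we
depend on the precise way in which these functions are called.

\begin{lem}\label{cm}
The result of a program of length $b\le\sqrt{\ell}$ can be computed in space
$O(\ell)$, not counting the space of a subroutine which evaluates the functions
$\varphi_r$ on explicitly given arguments. At most one call of this subroutine
is active at any time.
\end{lem}
\begin{proof}
Let $a:=\lceil\log\ell\rceil$ and $e:=\lceil\ell/a\rceil$. Let $K$ be the field
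with $2^{3a}$ elements, represented by polynomials over $GF(2)$ modulo an
irreducible polynomial. The latter can be found by exhaustive search in space
$O(a)$. Let $H\subset K$ consist of the $2^a$ polynomials of degree less than
$a$. After padding with zeros, a string of $\ell$ bits is a vector in $H^e$. We
let the functions $\varphi_r$ ignore the padding bits of their arguments.

A function $\varphi_r$ with $f\le13$ operands maps $H^{ef}$ to $H^e$. Extend it
to $K^{ef}$ by
\begin{equation}\label{lde}
\widehat\varphi_r(x):=\sum_{z\in H^{ef}}\varphi_r(z)
\prod_{j=1}^{ef}\;\prod_{c\in H\setminus\{z_j\}}\frac{x_j-c}{z_j-c}.
\end{equation}
Each coordinate is a polynomial of total degree at most
$13e(2^a-1)<|K|-1$. The sum (\ref{lde}) can be evaluated term by term in space
$O(\ell)$, with one call of the subroutine for each $z$.

We have $\sum_{\omega\in K\setminus\{0\}}\omega^j=0$ for $0<j<|K|-1$. For $j=0$
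this sum is $1$, since $|K|-1$ is odd. Consequently, for all $x,y\in K^{ef}$,
\begin{equation}\label{avg}
\sum_{\omega\in K\setminus\{0\}}\widehat\varphi_r(\omega x+y)
=\widehat\varphi_r(y).
\end{equation}

We use fourteen registers, each holding a vector in $K^e$, and we store $y_0$
separately. The procedure {\sc Add}$(r,R)$ adds $y_r$ to the register $R$ and
restores all other registers, whatever their initial contents are. For $r=0$,
it does so directly. For $r>0$, let $y_{r_1},\ldots,y_{r_f}$ be the operands of
the $r$th instruction, and let $R_1,\ldots,R_f$ be distinct registers other
than $R$. For each $\omega\in K\setminus\{0\}$, perform the following steps.
\begin{itemize}
\item[(1)] Multiply $R_1,\ldots,R_f$ by $\omega$.
\item[(2)] Call {\sc Add}$(r_j,R_j)$ for $j=1,\ldots,f$.
\item[(3)] Add $\widehat\varphi_r(R_1,\ldots,R_f)$ to $R$.
\item[(4)] Call {\sc Add}$(r_j,R_j)$ for $j=1,\ldots,f$ again.
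\item[(5)] Multiply $R_1,\ldots,R_f$ by $\omega^{-1}$.
\end{itemize}
Let $x$ be the initial content of $R_1,\ldots,R_f$, and let
$y=(y_{r_1},\ldots,y_{r_f})$. By induction on $r$, step (3) adds
$\widehat\varphi_r(\omega x+y)$ to $R$. Steps (4) and (5) restore $x$, since $K$
has characteristic two. By (\ref{avg}), the total amount added to $R$ is
$\widehat\varphi_r(y)=y_r$. Hence {\sc Add}$(b,R)$, started with all registers
zero, computes the result.

The registers occupy $O(ae)=O(\ell)$ bits. The recursion of {\sc Add} has depth
at most $b+1$. Each of its activations stores only an index $r$, an element
$\omega$ and $O(1)$ further bits. These data and the list of operands occupy
$O(b\log\ell)=O(\ell)$ bits. The subroutine is called only in step (3), and
this step contains no call of {\sc Add}.
\end{proof}

\section{The Construction of the Space-Efficient Parser}

We apply Lemma~\ref{cm} to a group of consecutive levels of (\ref{rec}).
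Substituting (\ref{rec}) into itself gives a program for $F_{i+d}$ whose
instructions apply either $F_i$ or one of the functions $g_{i',r}$. The
arguments of these instructions depend on the input, but the indices of their
operands do not. If $b_d$ is the length of this program then
$$b_0=1,\qquad b_{d+1}=12b_d+13\le 25b_d.$$
Put $D:=\lfloor(\log\ell)/10\rfloor\ge1$. For $d\le D$ we obtain
$b_d\le 25^D\le\sqrt\ell$. The program can be generated and written down in
space $O(\ell)$.

To compute $F_i(u)$ for $i>0$, let $d:=\min\{i,D\}$, and evaluate the program
which expresses $F_i$ by $F_{i-d}$ according to Lemma~\ref{cm}. A request for a
function $g_{i',r}$ is served directly in space $O(\ell)$. A request for
$F_{i-d}$ is served by a recursive call of the present algorithm, which gets
fourteen registers of its own. Most of these requests concern strings which are
not queries. This does no harm, since all functions are total.

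The argument of a recursive call is written out in full. So the call never has
to return to its caller for information, and each activation has at most one
active child. Let $W(i)$ be the maximal space used for $F_i$. Then
$$W(0)=O(\ell),\qquad W(i)\le W(i-\min\{i,D\})+O(\ell),$$
with constants independent of $i$. It follows that
$$W(h)=O\bigl(\ell\,(1+h/D)\bigr)=O(s+s\log t/\log s).$$

For $\theta\le t$, the answer to the query $(p_0,(p_0,0,0),\theta)$ of rank $h$
contains the state of $M$ after $\theta$ steps. With $\theta=t$ we learn whether
$M$ accepts. If $M$ produces output, we let each state record the output of the
step which led to it. The queries for $\theta=1,\ldots,t$, answered one after
the other in the same space, then reproduce the output. This proves the
following theorem.

\begin{theo}\label{aux}
Let $s\ge\log n$ and $t\le2^{O(s)}$ be computable in space $O(s)$. A
deterministic auxiliary pushdown automaton with space $s$ and time $t$ can be
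simulated, including its output, by a deterministic Turing machine in space
$$O\Bigl(s+\frac{s\log t}{\log s}\Bigr).$$
\end{theo}

The canonical parser of a fixed $LR(k)$-grammar is such an automaton with
$s=\Theta(\log n)$ and $t=O(n)$. For a language in LogDCFL, Sudborough's theorem
provides one with $s=\Theta(\log n)$ and polynomial $t$. Together with the space
hierarchy theorem, we obtain our main result.

\begin{theo}\label{main}
\begin{enumerate}
\item For every $LR(k)$-grammar $G$ there is a deterministic Turing machine
which decides whether a word of length $n$ belongs to $L(G)$ and, if so, writes
its right parse, using space $O(\log^2 n/\log\log n)$.
\item $\mathrm{LogDCFL}\subseteq\mathrm{DSPACE}(\log^2 n/\log\log n)
\subsetneq\mathrm{DSPACE}(\log^2 n)$.
\end{enumerate}
\end{theo}

\section{The Size of Deterministic Pushdown Machines}

We return to machines which have only a stack and read their input once. The
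grammar and $k$ are no longer fixed, and all constants are absolute.

\subsection{Parsers}

A parser may have to write a production which depends on information deep in
its stack. It cannot fetch this information, since it would destroy the upper
part of the stack, which it needs for later output. The following lemma makes
this precise. Choosing a configuration of minimal height is a classical device
for deterministic pushdown automata; for earlier size bounds, see
\cite{GHSU,Uk1}.

\begin{lem}\label{fool}
Let $G$ be unambiguous, let $X,Y\subseteq\Sigma^*$ and $z\in\Sigma^+$. Suppose
that $xz^ny\in L(G)$ for all $x\in X$, $y\in Y$ and $n\ge0$, and that the first
production $f_x(y)$ of its right parse does not depend on $n$. Suppose further
that the functions $f_x$ are nonconstant and pairwise distinct. Then every
pushdown parser for $G$ with state set $Q$ and stack alphabet $\Gamma$ satisfies
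$|Q||\Gamma||z|\ge|X|$.
\end{lem}
\begin{proof}
Fix $x\in X$ and run the parser on the infinite input $xzzz\cdots$. It reads
every symbol, since all words $xz^ny\$$ are accepted. It writes nothing, since
its first output would have to equal $f_x(y)$ for every $y$. Among the
configurations after the reading of $x$, choose one of minimal height. Let $q$
be its state, $\gamma Z$ its stack with top symbol $Z$, and $z'zz\cdots$ the
unread input, where $z'$ is the nonempty unread suffix of the current copy of
$z$. We show that $(q,Z,z')$ determines $f_x$.

Fix $y\in Y$. For $n\ge0$, let $C_n$ be the maximal computation which starts in
state $q$ with stack $Z$ and input $z'z^ny\$$. With $\gamma$ placed underneath,
$C_n$ is a part of the accepting computation on a sentence in $xz^*y$, and
nothing has been written before this part. Hence $C_n$ is finite, and if it
writes anything then its first output is $f_x(y)$.

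Assume that no $C_n$ writes anything. A right parse is not empty, so every
$C_n$ must end with an empty stack. By the minimality of $|\gamma Z|$, this
happens only after $z'z^n$ has been read. Thus the unread input is a suffix of
$y\$$. There are $n\ne n'$ such that $C_n$ and $C_{n'}$ end in the same state
with the same unread input. The two accepting computations continue in the same
way on the stack $\gamma$. So two different sentences receive the same right
parse, which is impossible.

Therefore some $C_n$ writes $f_x(y)$ as its first output. The computations
$C_n$ depend only on $(q,Z,z')$ and $y$. Since there are at most
$|Q||\Gamma||z|$ triples, the lemma follows.
\end{proof}

Let $k\ge0$, $\sigma\ge2$, $r\ge2$ and $\Sigma=\{0,\ldots,\sigma-1\}$. Choose
five distinct {\em code words}
$\mathsf n,\mathsf f_0,\mathsf f_1,\#,\mathsf e\in\{0,1\}^3$, and put
$\Lambda:=\{\mathsf n,\mathsf f_0,\mathsf f_1\}$. A {\em tree} of depth zero is
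$\mathsf f_0$ or $\mathsf f_1$. A tree of depth $i+1$ is $\mathsf n$ followed by
$\sigma$ trees of depth $i$. For a tree $T$ of depth $k$, let
$T(a_1,\ldots,a_k)$ be the index of the leaf reached through the children with
the numbers $a_1,\ldots,a_k$. Every function $\Sigma^k\to\{0,1\}$ arises in this
way.

The following grammar $G$ selects the tree behind the $r$th last $\#$ and
evaluates it at the address given by the last $k$ input symbols. Throughout,
$b$ ranges over $\{0,1\}$.
$$\begin{array}{ll}
S\to R,\quad R\to cR\mid\#A_{0,0} & (c\in\Lambda\cup\{\#\}),\\
A_{i,0}\to\mathsf n\,A_{i+1,a}\,a & (0\le i<k,\ a\in\Sigma),\\
A_{i,j}\to\mathsf f_b\,A_{i,j-1} & (1\le i\le k,\ 1\le j\le k\sigma),\\
A_{i,j}\to\mathsf n\,A_{i,j+\sigma-1} & (1\le i\le k,\ 1\le j\le k\sigma-\sigma+1),\\
A_{k,0}\to\mathsf f_b\,B_{1,b}, & \\
B_{j,b}\to c\,B_{j,b} & (1\le j\le r,\ c\in\Lambda),\\
B_{j,b}\to\#\,B_{j+1,b} & (1\le j<r),\\
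B_{r,b}\to\mathsf e. &
\end{array}$$
Its size is $O(k^2\sigma+r)$. The variable $A_{i,j}$ means that $i$ digits of
the address have been chosen and that $j$ subtrees remain to be skipped. In a
tree of depth $k$, this number never exceeds $k(\sigma-1)$. The variable
$B_{j,b}$ remembers the leaf and counts the code words $\#$.

\begin{lem}
$G$ is an $LR(k)$-grammar.
\end{lem}
\begin{proof}
A sentence is a sequence of code words which ends with its only $\mathsf e$,
followed by exactly $k$ terminals. This decomposition is unique. The production
$R\to\#A_{0,0}$ must generate the $r$th last $\#$. The digit chosen at
$A_{i,0}$, $i<k$, must be the $(i+1)$st last terminal. Every other choice of a
production is determined by the next code word. So $G$ is unambiguous.

Now consider two derivations as in the definition of $LR(k)$. The right side
$\beta$ either contains a variable or is $\mathsf e$. In the first case,
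$|w|,|y|\le k$, since at most $k$ terminals follow the variable of a sentential
form. In the second case, $|w|=|y|=k$ by the decomposition above. In both cases
$FIRST_k(w)=FIRST_k(y)$ implies $w=y$. The two derivations thus produce the
same sentential form, and by unambiguity they coincide.
\end{proof}

Let $X$ consist of the words $x=\#T_1\#T_2\cdots\#T_r$, where the $T_j$ are
trees of depth $k$ and not all $r\sigma^k$ leaves are equal. Let
$z:=\mathsf f_0$, and let $Y$ consist of the words
$$y=\#^{j-1}\,\mathsf e\,a_k\cdots a_1\qquad
(1\le j\le r,\ a_1,\ldots,a_k\in\Sigma).$$
In $xz^ny$, the $r$th last $\#$ is the one in front of $T_j$. Hence this word is
a sentence, and its right parse begins with $B_{r,b}\to\mathsf e$ for
$b=T_j(a_1,\ldots,a_k)$. Lemma~\ref{fool} gives
$$3|Q||\Gamma|\ge 2^{r\sigma^k}-2.$$
The size of the parser is at least $\sqrt{|Q||\Gamma|}$. Choosing $r$
proportional to the permitted size of the grammar, we arrive at the following
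theorem.

\begin{theo}\label{lower}
There are constants $c,c'>0$ such that for all $k\ge0$, $\sigma\ge2$ and
$m\ge c(k^2\sigma+1)$ there is an $LR(k)$-grammar of size at most $m$, with at
most $\sigma$ terminals, for which every pushdown parser has size at least
$2^{c'm\sigma^k}$.
\end{theo}

The canonical parser shows that the exponent is optimal up to a constant
factor. For fixed $k$, we may take $\sigma=\Theta(m)$, so that the worst-case
size is $2^{\Theta(m^{k+1})}$. For $\sigma=2$, we obtain $LR(k)$-grammars of size
$O(k^2)$ whose pushdown parsers have size at least $2^{2^k}$ for all large $k$.

\subsection{Recognizers}

A recognizer may discard the upper part of its stack before it knows how this
part has to be reduced. We use this freedom to avoid storing sets of lookaheads.
Inspecting the stack from the top is also the basis of the small parsers of
Fortes G\'alvez \cite{Fo}. Those parsers read the stack without removing
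anything, whereas our automaton is an ordinary pushdown automaton.

Let $G$ be any $LR(k)$-grammar, and add the production $S'\to S\$$. A
shift-reduce computation is {\em successful} if it ends by shifting $\$$ onto
the stack $S$. We use three standard facts \cite{Kn,AhUl}.
\begin{itemize}
\item[(a)] The viable prefixes are accepted by a deterministic finite automaton
with $2^{O(|G|)}$ states.
\item[(b)] A shift-reduce computation can be extended to a successful one, for a
suitable rest of the input, if and only if its stack is a viable prefix.
\item[(c)] Two successful computations whose inputs agree in the first $p+k+1$
symbols coincide up to and including the shift of the $(p+1)$st symbol.
\end{itemize}
Fact (c) holds because both computations are those of the canonical parser.

Let $N$ be the following nondeterministic implementation of shift-reduce
computations. Its stack starts with a bottom marker, which is never removed.
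Every other {\em entry} consists of a grammar symbol and the state of the
automaton from (a) after this symbol. A push inspects the top entry and is
allowed only if the result is a viable prefix. In its {\em neutral} state, $N$
either shifts the next input symbol or chooses a production of $G$. In the
latter case, it pops and checks the right side symbol by symbol, pushes the left
side and is neutral again. Thus $N$ has $O(|G|)$ states and $2^{O(|G|)}$
entries. Each move pushes one entry, pops one entry or leaves the stack
unchanged.

The deterministic automaton holds a stack $\gamma$ of $N$. Its finite control
contains a {\em window} with the input symbols at the positions
$p+1,\ldots,p+k+1$, or with the whole input if this is shorter. The number $p$
is not stored. The control also contains a set $E$ of pairs $(q,j)$, where $q$
is a state of $N$ and $j\ge0$ is less than the length of the window. Such a pair
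stands for the configuration of $N$ with state $q$ and stack $\gamma$ in which
$p+j$ symbols have been read. Initially $p=0$, $\gamma$ is the bottom marker,
and $E$ contains only the neutral state with $j=0$.

A pair {\em survives} if $N$ has a computation from this configuration which
ends by shifting the last symbol of the window and never pops the top entry of
$\gamma$. We call this computation a {\em witness}. Survival depends only on the
pair, the window and the top entry. The automaton repeatedly performs the first
applicable case.

\smallskip\noindent
{\em Case 1:} No pair in $E$ survives.

If the top entry is the bottom marker, reject. Otherwise pop it. Replace $E$ by
the set of all pairs which $N$ can reach from $E$ at the moment when it pops
this entry, before it has shifted the last symbol of the window.

\smallskip\noindent
{\em Case 2:} The window ends with $\$$.

Accept.

\smallskip\noindent
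{\em Case 3:} A pair $(q,0)\in E$ survives.

Fix a shortest witness, and let $\delta$ be the part of its stack above $\gamma$
just after its first shift. Push $\delta$ and advance the window by one symbol.
Let $E$ contain only the neutral state with $j=0$.

\smallskip\noindent
{\em Case 4:} Only pairs with $j\ge1$ survive.

Delete all pairs with $j=0$, decrease $j$ in the other pairs by one, and advance
the window by one symbol.

\begin{lem}
The automaton accepts exactly $L(G)\$$.
\end{lem}
\begin{proof}
In every case, the pairs in $E$ remain configurations which $N$ can reach on the
given input. The only viable prefix ending with $\$$ is $S\$$. So Case 2 occurs
only for sentences.

Now let the input be a sentence followed by $\$$, and let $C$ be its successful
computation. We claim that there is always a configuration $c$ on $C$, whose
stack has the prefix $\gamma$, with the following two properties.
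\begin{itemize}
\item[i)] Every pair in $E$ is the first configuration of height $|\gamma|$ on
some computation starting in $c$.
\item[ii)] The first configuration $c'$ of height $|\gamma|$ on $C$, from $c$
on, belongs to $E$.
\end{itemize}
At the beginning, let $c$ be the initial configuration.

In Case 1, $c'$ does not survive. Hence $C$ pops the top entry of $\gamma$
before it shifts the last symbol of the window. In particular, this entry is not
the bottom marker. Since the height changes by at most one per move, both
properties are preserved with the same $c$.

In Cases 3 and 4, follow $C$ up to $c$, then the computation from i) to the
surviving pair, and then the witness. By (b), this extends to a successful
computation $C'$ on a word with the same first $p+k+1$ symbols. By (c), $C$ and
$C'$ coincide up to and including the shift of the $(p+1)$st symbol. In Case 3,
the new configuration therefore lies on $C$, and we take it as the new $c$. In
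Case 4, assume that $c'$ has $j=0$. Then $c'$ lies in the common part of $C$ and
$C'$. So it is also the first configuration of height $|\gamma|$ on $C'$ from
$c$ on. But that configuration is the surviving pair, which has $j\ge1$. Hence
$c'$ is not deleted, and the claim is preserved.

The automaton thus never rejects. Each step other than acceptance advances the
window or shortens the stack. So Case 2 is eventually reached.
\end{proof}

Since $|\Sigma|\le|G|$, there are $2^{O((k+1)|G|)}$ windows and sets $E$. It
remains to bound the length of $\delta$ in Case 3. All entries of $\delta$ but
the last are pushed before the witness reads a symbol, and $N$ is neutral after
each push. Label each of these entries by the pair $(q,j)$ reached when the
witness pops it, or by ``never''.

Suppose that two equal entries have the same label. After pushing the lower
one, $N$ could perform the moves which originally followed the push of the upper
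one, up to its removal or the end of the witness. In the event of a removal, it
could then continue as after the removal of the lower one. This would give a
shorter witness. Hence all labelled entries are distinct, and
$|\delta|\le(k+1)2^{O(|G|)}$. This completes the proof of our last theorem.

\begin{theo}\label{recog}
For every $LR(k)$-grammar $G$, the language $L(G)\$$ is accepted by a
deterministic pushdown automaton of size $2^{O((k+1)|G|)}$.
\end{theo}

In particular, the binary grammars mentioned after Theorem~\ref{lower} have
deterministic recognizers of size $2^{O(k^3)}$, although their pushdown parsers
have doubly exponential size.

\section{Conclusion}

Deterministic context-free languages need less than $\log^2 n$ space. With a
stack as the only data structure, the canonical $LR(k)$-parser has the best
possible worst-case size up to the constant in the exponent, whereas recognizers
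can be exponentially smaller. The following problems are not settled here.
\begin{enumerate}
\item Does space $O(\log^{2-\epsilon}n)$ suffice for some $\epsilon>0$? Our
method handles only $\Theta(\log\log n)$ levels at a time, because the recursion
depth in Lemma~\ref{cm} is linear in the length of the program.
\item Can space $o(\log^2 n)$ be combined with polynomial time? For the parser
of Theorem~\ref{main} we only have the bound $n^{O(\log n/\log\log n)}$.
\item Does Theorem~\ref{main} extend to all unambiguous grammars?
\item Is the exponent $(k+1)|G|$ in Theorem~\ref{recog} optimal?
\end{enumerate}

\end{document}
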